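\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\mass}{\mathbf M}
\newcommand{\per}{\mathrm{per}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sing}{\operatorname{Sing}}
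\newcommand{\reg}{\operatorname{Reg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Rectifiable calibrated cycles with real multiplicities]
{Existence and flexibility of rectifiable calibrated cycles with real multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a closed Calabi--Yau manifold of complex dimension at least $3$, and on a closed $G_2$ or ${\rm Spin}(7)$ manifold, every strictly positive cycle is a weak limit of homologous real rectifiable cycles which are exactly calibrated. In particular all these manifolds contain calibrated rectifiable cycles, in an open cone of homology classes. The cycles we construct are not superpositions of integral cycles in any open set. Hence Almgren's regularity theorem has no extension to real multiplicities, and the structure theorems of King and Siu have no special Lagrangian, associative, coassociative or Cayley analogue, even in Euclidean space.
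\end{abstract}

\maketitle

This paper asks what remains of the theory of calibrated currents when they are still rectifiable, but their multiplicities are real numbers.

\begin{definition}\label{d:positive}
Let $(M,g)$ be a Riemannian manifold of dimension $m+n$ and $\phi$ a smooth $m$-form of comass at most $1$. For $z\in M$ let $\cG_z$ be the set of unit simple $m$-vectors $\tau$ with $\phi_z(\tau)=1$, let $\Lambda_z$ be its linear span and let $\cP_z\subset\Lambda_z$ be the convex cone that it generates.

An $m$-current $T$ of locally finite mass is \emph{positive} if $\vec T(z)\in\cP_z$ for $\|T\|$-a.e.\ $z$. It is \emph{strictly positive} if it is given by integration against a continuous $m$-vector field lying in the interior of $\cP_z$, relative to $\Lambda_z$, at every point. A positive rectifiable current, with integer or real multiplicities, is called \emph{semicalibrated}, and \emph{calibrated} if $d\phi=0$.
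\end{definition}

For integer multiplicities there is a complete partial regularity theory. The following theorem is due to Almgren \cite{Alm} (see also \cite{DS}) when $\phi$ is closed, and to Spolaor \cite{Sp} in general.

\begin{theorem}\label{t:almgren}
Let $A$ be a semicalibrated locally integral $m$-current without boundary in an open subset of $M$. Outside a relatively closed set $\sing(A)$ of Hausdorff dimension at most $m-2$, the support of $A$ is a smooth submanifold $\reg(A)$, on which $A$ has locally constant multiplicity.
\end{theorem}

The set $\sing(A)$ is moreover $(m-2)$-rectifiable \cite{MPSS}, although it can be fractal \cite{Liu}.

Integer multiplicities come at a price, because it is very hard to show that calibrated integral cycles exist. Positive cycles with real coefficients, on the other hand, are abundant \cite{Fe,HL2}, and they arise naturally, for instance from pseudoholomorphic maps \cite{CR,Ca}. Real rectifiable cycles lie between the two classes. They need not have regular points, for the trivial reason that a countable sum of integral cycles with small weights can have dense support. The natural extension of Theorem \ref{t:almgren} would say that such sums are the only examples.

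In complex geometry this is true. By the theorems of King \cite{Ki} and Siu \cite{Siu}, a closed positive rectifiable current is a countable positive combination of analytic subvarieties (see also \cite{TY}). We show that for the other calibrations of special holonomy the situation is the opposite one.

\begin{assumption}\label{a:main}
$M$ is closed and connected, and $\phi$ is one of the following parallel calibrations.
\begin{itemize}
\item[(SL)] $(M,\omega,\Omega)$ is Calabi--Yau of complex dimension $m\geq3$, and $\phi=\re\Omega$.
\item[(A)] $M^7$ has a torsion-free $G_2$-structure $\varphi$, and $\phi=\varphi$.
\item[(CA)] $M^7$ has a torsion-free $G_2$-structure $\varphi$, and $\phi=*\varphi$.
\item[(C)] $M^8$ has a torsion-free ${\rm Spin}(7)$-structure, and $\phi$ is the Cayley form.
\end{itemize}
The holonomy may be a proper subgroup of the structure group. In particular flat tori are allowed. In all cases the codimension $n$ is at least $3$.
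\end{assumption}

By a \emph{boundary} we mean a current which vanishes on all closed forms. Our main result is the following.

\begin{theorem}\label{t:main}
Let Assumption \ref{a:main} hold, let $T_0$ be a strictly positive current and let $\sigma>0$. Then there are smooth embedded calibrated open discs $L_j$, with $\cH^m(L_i\cap L_j)=0$ for $i\neq j$, and nonnegative functions $\psi_j\in C_c^\infty(L_j)$, such that the calibrated rectifiable current
\[
T=\sum_{j=1}^\infty\psi_j\cur{L_j}
\]
has finite mass and satisfies the following.
\begin{itemize}
\item[(i)] $T-T_0$ is a boundary, and $|(T-T_0)(\alpha)|\leq\sigma\|\alpha\|_{C^1}$ for every $m$-form $\alpha$.
\item[(ii)] There is no nonempty open set $U$ in which $T$ can be written as $\int A_s\,d\lambda(s)$, with $\lambda$ a positive measure and each $A_s$ a calibrated locally integral current without boundary in $U$.
\end{itemize}
\end{theorem}

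If $T_0$ is a cycle then so is $T$, and $T$ minimizes mass in its real homology class. Every term of the series has nonzero boundary unless it vanishes, and these boundaries cancel only in the infinite sum. Lifting $T$ from a flat torus we get examples in $\C^3$, $\R^7$ and $\R^8$ with their standard calibrations.

The theorem is also an existence result. Let $H_\phi\subset H_m(M;\R)$ be the subspace of the classes which contain a cycle with values in $\Lambda$. It clearly contains the class of every positive cycle.

\begin{corollary}\label{c:hodge}
Under Assumption \ref{a:main}, the classes of calibrated real rectifiable cycles contain a nonempty open cone of $H_\phi$. Every class in $H_\phi$ is represented by the difference of two such cycles.
\end{corollary}

If the holonomy is exactly $G_2$ or ${\rm Spin}(7)$, then $H_\phi$ is all of $H_m(M;\R)$. If it is exactly ${\rm SU}(3)$, then $H_\phi$ is the hyperplane on which $\im\Omega$ vanishes (cf.\ \cite{Jo}). The K\"ahler analogue of Corollary \ref{c:hodge} is false, since a generic complex torus has no proper subvarieties of positive dimension. The restriction $m\geq3$ in (SL) is necessary, because special Lagrangian surfaces are holomorphic curves for another complex structure.

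We know of no earlier result which produces exactly calibrated rectifiable cycles on every manifold as in Assumption \ref{a:main}. The closest works are the following. Harvey and Lawson \cite{HL2} characterize by duality the classes which contain positive currents, with no rectifiability. Kol\'a\v r \cite{Ko} uses real multiplicities to build irregular stationary rectifiable varifolds, without a calibration. Caniato \cite{Ca} applies Theorem \ref{t:almgren} to certain non-integral cycles by writing them as superpositions of integral ones. Part (ii) shows that such a representation does not exist in general.

We stress the limits of the result. The multiplicity of $T$ is not bounded away from zero. We obtain no integral cycle, and nothing new about the singular sets or the tangent cones of integral currents.\\

The proof of Theorem \ref{t:main} has two steps, which correspond to the two parts of the paper.

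\begin{itemize}
\item[(CO)] We \emph{concentrate} a diffuse current, tangent to a local calibrated foliation, onto a fine lattice of leaves. This changes the boundary, since the multiplicity varies along each leaf. We restore it with a diffuse correction of small mass, which is positive up to an arbitrarily small bounded error.
\item[(IT)] We \emph{iterate}. At each stage almost all the diffuse part is split into pieces tangent to foliations and concentrated. The diffuse mass tends to zero, while the discs already produced are never modified.
\end{itemize}

The scheme is in the spirit of convex integration \cite{Na,Gr}, and (CO) uses a standard two-scale expansion. The new point is the positivity of the correction. At distance $t$ from a leaf, the flux which feeds the leaf has size $t^{1-n}$. It can be carried by a positive current of density $t^{-a}$, whose planes have a total squared tilt of density $t^{-b}$, provided $a+b>2n-2$. Finite mass requires $a<n$, and so we need
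\begin{equation}\label{e:heuristic}
b>n-2 .
\end{equation}
The tilt, however, must itself form a closed current. In complex geometry this rules out \eqref{e:heuristic}, because the logarithm of the distance from a complex plane is plurisubharmonic. In our geometries a closed field satisfying \eqref{e:heuristic} is generated by the Coulomb field $x/|x|^3$ of $\R^3$. This is the linearization at infinity of the ${\rm SO}(3)$-invariant special Lagrangians of Harvey and Lawson \cite{HL1}.

\subsection{Plan of the paper}
Section 1 is preliminary. It contains the linear algebra and the construction of the singular field just described. In the first part, Section 2 states the concentration result and the two tools it requires, and Section 3 contains their proofs. In the second part, Section 4 carries out the iteration and Section 5 proves that the limit is not a superposition of integral cycles.

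\section{Calibrated planes}

\subsection{Notation and normal forms}
In this section we work in a fixed tangent space and omit the point $z$. We do not distinguish an oriented plane from its unit $m$-vector, and $\iota_\zeta$ denotes contraction. In the four cases of Assumption \ref{a:main} we set, respectively,
\[
G={\rm SU}(m),\ G_2,\ G_2,\ {\rm Spin}(7)\qquad\text{and}\qquad d=m,\ 3,\ 3,\ 4 .
\]
Fix $\tau\in\cG$ and let $H\subset G$ be its stabilizer. Let $e_1,\dots,e_m$ be an oriented orthonormal basis of $\tau$. For a linear map $P\colon\tau\to\tau^\perp$ we write
\[
(e_1+Pe_1)\wedge\dots\wedge(e_m+Pe_m)=\tau+\xi_1(P)+\xi_2(P)+\dots,
\]
where $\xi_k$ is homogeneous of degree $k$. Let $K\subset{\rm Hom}(\tau,\tau^\perp)$ be the tangent space to $\cG$ at $\tau$, and let $\Lambda^\perp$ be the space of $m$-covectors which vanish on $\cG$.

\begin{lemma}\label{l:forms}
\begin{itemize}
\item[(a)] $\cG=G/H$ is an irreducible symmetric space. The group $H$ acts irreducibly on $K$ and transitively on the unit sphere of $\tau^\perp$.
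\item[(b)] We can choose the $e_j$, and orthonormal vectors $f_1,\dots,f_d\in\tau^\perp$, as follows. If the span of $\{e_j,f_j\}_{j\leq d}$ is identified with $\C^d$ by $f_j=ie_j$, then the product of any special Lagrangian plane of $\C^d$ with $e_{d+1}\wedge\dots\wedge e_m$ is calibrated. In particular $K$ contains all traceless symmetric $d\times d$ matrices.
\item[(c)] In the four cases $\Lambda^\perp$ is, respectively, the space of the forms $\omega\wedge\beta+c\im\Omega$, the space of the forms $\iota_v{*\varphi}$, the space of the forms $v^\flat\wedge\varphi$, and a $7$-dimensional space of self-dual forms.
\item[(d)] For $\lambda\in\R^d$ let $D_\lambda e_j=\lambda_jf_j$ if $j\leq d$, and $D_\lambda e_j=0$ otherwise. Up to the action of $H$, every element of $K$ is some $D_\lambda$ with $\sum\lambda_j=0$, and every element of $\cG$ is
\[
\tau(\theta)=\bigwedge_{j\leq d}(\cos\theta_j\,e_j+\sin\theta_j\,f_j)\wedge e_{d+1}\wedge\dots\wedge e_m\qquad\text{with }\sum\theta_j=0 .
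\]
\item[(e)] If $\zeta\neq0$ is a covector vanishing on $\tau$, then $\iota_\zeta$ maps $\xi_1(K)$ onto $\bigwedge_{m-1}\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Statements (a)--(c) are classical, see \cite[Chapters III and IV]{HL1} and \cite{Jo}. The symmetric involution is conjugation by the reflection across $\tau$, and (b) expresses the inclusions ${\rm SU}(3)\subset G_2$ and ${\rm SU}(4)\subset{\rm Spin}(7)$.

The diagonal torus of ${\rm SU}(d)$ is a maximal torus of $G$ and it is inverted by the involution. Its orbit is therefore a maximal flat of $G/H$, and (d) is Cartan's conjugacy theorem \cite[Chapter V, \S6]{He}.

For (e) we may assume $\zeta=f_1^\flat$, by (a). We have $\iota_\zeta\xi_1(P)=\iota_{(P^Tf_1)^\flat}\tau$, and by (b) the vectors $P^Tf_1$ with $P\in K$ include $e_1,\dots,e_d$. This settles all cases but (CA). In that case the stabilizer of $f_1$ in $H$ is ${\rm U}(2)$. It acts irreducibly on $\tau$ and preserves the space $\{P^Tf_1:P\in K\}$, which is thus all of $\tau$.
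\end{proof}

The average of $\cG$ with respect to Haar measure is $G$-invariant and lies in the interior of $\cP$. It defines a parallel, hence closed, strictly positive current on $M$, which we denote by $\vec\phi$.

The next lemma says that a supporting hyperplane of $\cP$ at $\tau$ is never flat to second order.

\begin{lemma}\label{l:support}
If $P\in K$, then $\xi_1(P),\xi_2(P)\in\Lambda$. Let $\alpha$ be an $m$-covector which is nonnegative on $\cG$ and vanishes at $\tau$. Then the quadratic form $P\mapsto\alpha(\xi_2(P))$ is nonnegative on $K$. If it vanishes identically on $K$, then $\alpha\in\Lambda^\perp$.
\end{lemma}

\begin{proof}
The hypotheses on $\alpha$ are invariant under $H$. By Lemma \ref{l:forms}(d) it is thus enough to consider the maps $D_\lambda$ and the planes $\tau(\theta)$.

The graph of $D_\lambda$ is calibrated if $\lambda$ is small and $s(\lambda):=\im\prod_j(1+i\lambda_j)=0$. Since $s(\lambda)=\sum\lambda_j+O(|\lambda|^3)$, for every $\lambda$ with $\sum\lambda_j=0$ there is a curve $r\lambda+O(r^3)$ in $\{s=0\}$. Differentiating the graphs along this curve we get $\xi_1(D_\lambda),\xi_2(D_\lambda)\in\Lambda$.

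Let $p(\lambda)=\sum_k\alpha(\xi_k(D_\lambda))$. This polynomial is affine in each variable, vanishes at $0$, and is nonnegative on $\{s=0\}$ near $0$. Its linear part must then be $c\sum\lambda_j$ for some $c$. The polynomial $p-cs$ has no linear part, and its quadratic part is $\alpha(\xi_2(D_\lambda))$. Using the same curves, we see that the lowest nonzero homogeneous part of $p-cs$ is nonnegative on $\{\sum\lambda_j=0\}$. This proves the first assertion on $\alpha$.

Assume now that the quadratic form vanishes on $K$, and that $p-cs$ has lowest nonzero part $\sum_{|I|=k}c_I\prod_{j\in I}\lambda_j$. Fix $I$ and restrict to the vectors $\lambda$ with zero sum which are supported in $I$. If $k=2$ we get $c_I=0$ by assumption. If $k\geq3$ we get $c_I=0$ because $\prod_{j\in I}\lambda_j$ takes both signs there. This is a contradiction, so $p=cs$. It follows that $\alpha(\tau(\theta))=c\sin(\sum\theta_j)$, which is zero when $\sum\theta_j=0$.
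\end{proof}

\subsection{The singular field}
For a field $N$ of $m$-vectors defined on $\tau^\perp$ we set $\dv N=\sum_j\iota_{dy_j}\partial_{y_j}N$. Here $y_j$ are linear coordinates on $\tau^\perp$, and the $dy_j$ are extended by zero on $\tau$. For the rest of the paper we fix the exponents
\begin{equation}\label{e:ab}
a:=n-\tfrac18,\qquad b:=n-\tfrac74 .
\end{equation}

\begin{proposition}[Singular field]\label{p:field}
There are a smooth $H$-equivariant map $N\colon\tau^\perp\setminus\{0\}\to\Lambda$, homogeneous of degree $-b$, and constants $\Gamma,\kappa>0$, with the following properties.
\begin{itemize}
\item[(i)] $\dv N=0$ in the sense of distributions on $\tau^\perp$.
\item[(ii)] Let $e\in\tau^\perp$ be a unit vector, $\mu\geq\Gamma\nu>0$, $E\in\xi_1(K)$ and $X\in\Lambda$. If $|E|^2\leq\kappa\mu\nu$ and $|X|\leq\kappa\nu$, then
\[
\mu\,\tau+\nu\,N(e)+E+X\in\cP .
\]
\end{itemize}
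\end{proposition}

\begin{proof}
\emph{Step 1: the Coulomb field.} Identify the spans of $e_1,e_2,e_3$ and of $f_1,f_2,f_3$ with $\R^3$, and call the second one $F$. For $v\in F\setminus\{0\}$ set $P_v={\rm Id}-3\,v\otimes v/|v|^2$, extended by zero on $e_4,\dots,e_m$. By Lemma \ref{l:forms}(b), $P_v\in K$. We claim that the measure
\[
N_0=|v|^{-3/2}\,\xi_2(P_v)\,d\cH^3|_F
\]
is divergence free.

Indeed, $u(x)=x/|x|^3$ is a diffeomorphism of $\R^3\setminus\{0\}$. Writing $v=u(x)$ we have $Du=|x|^{-3}P_v$, $|\det Du|=2|x|^{-9}$ and $|x|^3=|v|^{-3/2}$. So the push-forward under $u$ of the closed $2$-current $e_i\wedge e_j\,dx$ is $\frac12|v|^{-3/2}P_ve_i\wedge P_ve_j\,dv$. This current is closed in $F\setminus\{0\}$. It is also closed across the origin, because its mass in the ball of radius $r$ is $O(r^{3/2})=o(r)$. Up to constant factors in $\bigwedge_{m-2}\tau$, these currents are the components of $N_0$, and the claim follows.

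\medskip
\emph{Step 2: definition of $N$.} We average over $H$ and convolve with a Riesz kernel:
\begin{equation}\label{e:N}
N(y):=\int_H\int_F|y-hv|^{\frac14-n}\,|v|^{-\frac32}\,\xi_2(h\cdot P_v)\,d\cH^3(v)\,dh .
\end{equation}
Since $n\geq3$, the integral converges absolutely for a.e.\ $y$. It is equivariant and homogeneous of degree $\frac14-n-\frac32+3=-b$. As $H$ is transitive on the unit sphere, the integral converges for every $y\neq0$, and $N$ is smooth there. By Lemma \ref{l:support} it takes values in $\Lambda$. Averaging and convolution preserve the equation $\dv N_0=0$, so (i) holds.

\medskip
\emph{Step 3: positivity.} Let $\alpha$ be a nonzero linear form on $\Lambda$, nonnegative on $\cG$, with $\alpha(\tau)=0$. By Lemma \ref{l:support} the quadratic form $\alpha\circ\xi_2$ is nonnegative and not identically zero on $K$. It cannot vanish on the $H$-orbit of any $P_v$, because this orbit spans $K$. By \eqref{e:N} we conclude that $\alpha(N(e))>0$ for every unit vector $e$.

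We claim that there are $\Gamma_0,\kappa_0>0$ such that $\alpha(\Gamma_0\tau+N(e))\geq\kappa_0$ for all unit $e$ and all $\alpha$ of norm $1$ which are nonnegative on $\cG$. Otherwise there are $\alpha_j\to\alpha$ and $e_j'\to e$ with $\alpha_j(j\tau+N(e_j'))\leq1/j$. Then $\alpha(\tau)=0$ and $\alpha(N(e))\leq0$, a contradiction. By duality the claim gives
\begin{equation}\label{e:interior}
\Gamma_0\tau+N(e)+X\in\cP\qquad\text{for all }X\in\Lambda\text{ with }|X|\leq\kappa_0 .
\end{equation}

Set $\Gamma=2\Gamma_0$, and let $\mu,\nu,E,X$ be as in (ii). Write $E=\frac\mu2\xi_1(P)$ with $P\in K$. Then $|P|^2\leq C\kappa\nu/\mu$, so $P$ is small if $\kappa$ is. Since $K$ is the tangent space to $\cG$, the cone $\cP$ contains an element $\tau+\xi_1(P)+O(|P|^2)$. Hence $\frac\mu2\tau+E$ is the sum of an element of $\cP$ and of a vector $X'\in\Lambda$ with $|X'|\leq C\kappa\nu$. What is left is
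\[
\Big(\frac\mu2-\Gamma_0\nu\Big)\tau+\nu\Big(\Gamma_0\tau+N(e)+\frac{X+X'}\nu\Big),
\]
which belongs to $\cP$ by \eqref{e:interior} if $\kappa$ is small.
\end{proof}

By equivariance, $N$ determines a field $N_\tau$ on $\tau^\perp$ for every calibrated plane $\tau$ tangent to $M$. It depends smoothly on $\tau$, and the constants $\Gamma,\kappa$ are the same for all planes.

\part{Concentration}

\section{Concentration: main statements}

From now on Assumption \ref{a:main} is in force. We identify an integrable $m$-vector field with the current that it defines.

\begin{definition}[Elementary currents]\label{d:elementary}
A \emph{calibrated chart} is a chart $z=(x,y)$ with values in a product of balls of $\R^m\times\R^n$, smooth up to the boundary, whose \emph{leaves} $\{y={\rm const}\}$ are calibrated when oriented by
\[
\bar\tau:=\partial_{x_1}\wedge\dots\wedge\partial_{x_m}.
\]
An \emph{elementary current} is a current $S(\alpha)=\int f\,\alpha(\bar\tau)\,dx\,dy$, where $f\geq0$ is smooth and compactly supported in a calibrated chart.
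\end{definition}

\begin{definition}[Tame fields]
A section $X$ of $\Lambda$ is \emph{tame} if it is integrable, and continuous outside a closed set of measure zero. It is \emph{uniformly positive} if $X-\delta\vec\phi\in\cP$ a.e.\ for some $\delta>0$.
\end{definition}

The main result of this part is the following.

\begin{proposition}[Concentration]\label{p:conc}
Let $S$ be an elementary current, $\delta>0$, and $Z\subset M$ a Borel set with $\cH^m(Z)<\infty$. Then there are finitely many distinct leaves $L_j$ of the chart with $\cH^m(L_j\cap Z)=0$, nonnegative functions $\psi_j\in C^\infty_c(L_j)$ and a tame field $X$ such that, setting $R=\sum_j\psi_j\cur{L_j}$,
\begin{itemize}
\item[(i)] $R+X-S$ is a boundary;
\item[(ii)] $X+\delta\vec\phi\in\cP$ a.e.;
\item[(iii)] $\|X\|_{L^1}\leq\delta$, and $|(R-S)(\alpha)|\leq\delta\|\alpha\|_{C^1}$ for every $\alpha$.
\end{itemize}
\end{proposition}

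We will use two auxiliary lemmas. The first, a local version of McLean's deformation theory \cite{McL}, provides enough elementary currents. The second removes boundaries without leaving the bundle $\Lambda$.

\begin{lemma}[Calibrated charts]\label{l:charts}
Let $z_0\in M$ and $\tau\in\cG_{z_0}$. There are arbitrarily small calibrated charts around $z_0$ whose leaf through $z_0$ has tangent plane arbitrarily close to $\tau$.
\end{lemma}

Let $\bH$ be the harmonic projection on $m$-currents. The Hodge Laplacian commutes with the projections onto the subbundles of forms defined by the holonomy reduction (\cite{Ch}, see also \cite[\S3.5]{Jo}). Hence $\bH W$ takes values in $\Lambda$ whenever $W$ does.

\begin{lemma}[Correction operator]\label{l:G}
There is a pseudodifferential operator $\bG$ of order $-1$, from $(m-1)$-currents to $m$-currents, with the following property. If $W$ is a current with values in $\Lambda$, then $W-\bG\partial W-\bH W$ takes values in $\Lambda$ and is a boundary.
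\end{lemma}

The only further property of $\bG$ that we need is common to all operators of order $-1$. It acts by integration against a kernel which is smooth off the diagonal and bounded by $C\dist(z,z')^{1-m-n}$.

\section{Concentration: proofs of the main results}

\subsection{Proof of Lemma \ref{l:charts}}
Choose coordinates centred at $z_0$ in which the structure at $z_0$ is the standard one and $\tau=\R^m\times\{0\}$. In case (SL) take them to be Darboux coordinates. Dilate by $1/r$. The rescaled structures depend smoothly on $r$, and at $r=0$ they are flat.

We look for calibrated graphs of maps $u\colon\overline{B}{}^m\to\R^n$ close to a constant $v\in\R^n$. For $r=0$ the constants are solutions. We check that in each case the linearized equation has a bounded right inverse in H\"older spaces.

In case (SL) we take $u=\nabla(v\cdot x+h)$, with $h\in C^{2,1/2}$ vanishing on the boundary. The equation says that $\im\Omega$ vanishes on the graph, and its linearization is the Laplacian.

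In cases (A) and (C) the set $\cG$ has codimension $4=n$ in the Grassmannian. The equation is thus a first order system of four equations in four unknowns. Its linearization has constant coefficients, and it is elliptic because, by Lemma \ref{l:forms}(d), $K$ contains no map of rank one. A right inverse $C^{0,1/2}\to C^{1,1/2}$ is obtained by extending the datum and convolving with the fundamental solution.

In case (CA) the equation says that $\varphi$ vanishes on the graph. The pull-back of $\varphi$ belongs to the Banach space of closed $3$-forms of class $C^{0,1/2}$. If $\R^3$ is identified with the self-dual $2$-forms, the linearization is $u\mapsto du$. A closed $3$-form of class $C^{0,1/2}$ has a primitive $\gamma\in C^{1,1/2}$ which depends linearly and continuously on it \cite[Chapter 8]{CDK}. Extend the anti-self-dual part $\gamma^-$ with compact support, and let $\beta=2d^*\Delta^{-1}\gamma^-$. Then $(d\beta)^-=\gamma^-$, so $\gamma-d\beta$ is a self-dual primitive.

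The implicit function theorem now gives solutions $u_{r,v}$, depending smoothly on $(r,v)$, with $u_{0,v}\equiv v$. For small $r$ the map $(x,v)\mapsto(x,u_{r,v}(x))$ is $C^1$-close to the identity. The graphs are minimal, so this map is smooth in the interior by elliptic regularity, applied to $u_{r,v}$ and to its derivatives in $v$. Its inverse, suitably restricted, is the required chart.\qed

\subsection{Proof of Lemma \ref{l:G}}
Represent $W$ by an $n$-form $\beta$ with distributional coefficients, so that $W(\alpha)=\int\beta\wedge\alpha$. Then $\partial$ corresponds to $\pm d$, and $W$ takes values in $\Lambda$ if and only if $\beta\wedge\gamma=0$ for every section $\gamma$ of $\Lambda^\perp$. Let $\Delta^{-1}$ be the Green operator and $U=d^*\Delta^{-1}d\beta$. Then
\begin{equation}\label{e:U}
\beta-U-\bH\beta\quad\text{is exact},
\end{equation}
and both $\beta$ and $\bH\beta$ are annihilated by $\Lambda^\perp$. It suffices to find an operator $Q$ of order $0$ such that $QU$ is exact and $U-QU$ is annihilated by $\Lambda^\perp$. Indeed we can then take $\bG=\pm(1-Q)d^*\Delta^{-1}$. We use Lemma \ref{l:forms}(c).

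\medskip
\emph{Cases (A) and (C).} The operator $d$, acting on sections of $\Lambda^\perp$, has injective symbol. In case (C) this holds because a self-dual form $\gamma$ with $\zeta\wedge\gamma=0$ also satisfies $\iota_\zeta\gamma=0$. In case (A), for a unit covector $\zeta$ write $\varphi=\zeta\wedge\omega_0+\re\Omega_0$ and $v^\flat=c\zeta+v'$ with $v'\perp\zeta$. Then
\[
*(\zeta\wedge\iota_v{*\varphi})=\pm\iota_\zeta(v^\flat\wedge\varphi)=\pm(c\re\Omega_0-v'\wedge\omega_0),
\]
which vanishes only if $v=0$.

By \eqref{e:U}, $\int U\wedge\gamma=0$ for all closed sections $\gamma$ of $\Lambda^\perp$. Elliptic theory then gives an $(n-1)$-form $u$, obtained from $U$ by an operator of order $-1$, such that $\int(U-du)\wedge\gamma=0$ for all sections $\gamma$ of $\Lambda^\perp$. We set $QU=du$.

\medskip
\emph{Case (CA).} The condition to be achieved is $(U-QU)\wedge\varphi=0$. By \eqref{e:U} the form $U\wedge\varphi$ is exact. Wedging with $\varphi$ is a parallel isomorphism from $2$-forms to $5$-forms. If $\mathsf I$ denotes its inverse, we set $QU=d\,\mathsf I\,d^*\Delta^{-1}(U\wedge\varphi)$.

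\medskip
\emph{Case (SL).} Wedging with $\omega$ is a parallel isomorphism from $(m-1)$-forms to $(m+1)$-forms. As in the previous case, we can subtract an exact form from $U$ and obtain $U_1$ with $U_1\wedge\omega=0$. By \eqref{e:U} the top form $U_1\wedge\im\Omega$ has integral zero.

Let $\Theta=*\im\Omega$, a parallel form of type $(m,0)+(0,m)$, and for a function $u$ let $V_u=d(\iota_{\nabla u}\Theta)$. Since $\Theta\wedge\omega=0$, we have $V_u\wedge\omega=\pm\Theta\wedge dd^cu$, which vanishes by type. Moreover $V_u$ is the Lie derivative of $\Theta$ along $\nabla u$. The Hermitian part of $\nabla^2u$ multiplies $\Theta$ by $\frac12{\rm tr}\,\nabla^2u$, and the remaining part produces forms of type $(m-1,1)+(1,m-1)$. Hence
\[
V_u\wedge\im\Omega=\tfrac12({\rm tr}\,\nabla^2u)\,\Theta\wedge\im\Omega .
\]
Solving a Poisson equation we find $u$ with $(U_1-V_u)\wedge\im\Omega=0$. We set $QU=U-U_1+V_u$.\qed

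\subsection{Periodic profiles}
We recall an elementary fact. Let $F$ be smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $-c$, with $0<c<n$. Then $\hat F$ is smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $c-n$, and every such function is a Fourier transform of this kind. Set
\[
F^{\per}(Y):=\sum_{k\in\Z^n\setminus\{0\}}\hat F(k)\,e^{2\pi i\,k\cdot Y}.
\]
Then $F^\per$ is an integrable periodic function, smooth outside $\Z^n$, and
\begin{equation}\label{e:per}
F^\per-F\ \text{ is bounded near }0 .
\end{equation}
To see this, cut off $\hat F$ in $\{|k|<\frac12\}$. This changes $F$ by a smooth function and makes it rapidly decreasing at infinity, so that Poisson's summation formula applies. If $F$ depends smoothly on parameters, the same conclusions hold, locally uniformly, for its derivatives with respect to them.

\subsection{Proof of Proposition \ref{p:conc}}
In the chart we represent currents by multivector fields integrated against $dx\,dy$. Then $\partial=-\dv$, where $\dv=\sum_j\iota_{dz_j}\partial_{z_j}$. Passing to the Riemannian volume multiplies all fields by a smooth positive function, and this only affects the constants.

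Let $S=f\bar\tau$, and let $\tau_z$ be the tangent plane of the leaf through $z$. Fix a smooth function $0\leq w\leq1$, compactly supported in the chart and equal to $1$ on $\spt f$, and set
\[
\ell:=16n,\qquad\chi:=w^\ell .
\]
We use two small parameters $0<\eps\leq\eta\leq1$, the fast variable $Y=y/\eps-Y_0$, and the function $t=\dist(Y,\Z^n)$. Only countably many leaves meet $Z$ in a set of positive measure. So we can choose $Y_0$ in such a way that the leaves $\{t=0\}$ do not. Constants $C$ are independent of $\delta$, $\eta$, $\eps$ and $Y_0$.

The exponents \eqref{e:ab} satisfy $a+b(1-2/\ell)\geq2n-2$ and $b(1-2/\ell)\geq n-2$. Since $t$ is bounded and $s^{1-2/\ell}\leq1+s$ for $s\geq0$, we get
\begin{align}
w^{2\ell-2}\,t^{2-2n}&\leq C\,(\chi t^{-a})(\chi t^{-b})^{1-2/\ell}\leq C\,(1+\chi t^{-a})(1+\chi t^{-b}),\label{e:young1}\\
w^{\ell-2}\,t^{2-n}&\leq C\,(\chi t^{-b})^{1-2/\ell}\leq C\,(1+\chi t^{-b}).\label{e:young2}
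\end{align}

\medskip
\emph{Step 1: the ansatz.} For a field depending on $(z,Y)$, let $\dv_z$ be the divergence at fixed $Y$, and $\dv_Y=\sum_j\iota_{dy_j}\partial_{Y_j}$. After the substitution $Y=y/\eps-Y_0$ we have $\dv=\dv_z+\eps^{-1}\dv_Y$.

Let $A_z\colon\R^n\to\tau_z^\perp$ be the inverse of the restriction of $dy$ to $\tau_z^\perp$, and set $N_z(Y)=N_{\tau_z}(A_zY)$. By Proposition \ref{p:field}(i), $\iota_{k\cdot dy}\hat N_z(k)=0$ for $k\neq0$. Therefore
\begin{equation}\label{e:divN}
\dv_YN_z^\per=0 .
\end{equation}
Let $\mathsf D$ be the sum of the Dirac masses at the points of $\Z^n$, let $\rho(Y)=|Y|^{-a}$, and set
\[
h(z,Y):=f(z)\,(\mathsf D(Y)-1)+\eta\,\chi(z)\,\rho^\per(Y).
\]
Its mean in $Y$ is zero, and its other Fourier coefficients are $\hat h(z,k)=f(z)+c_0\eta\chi(z)|k|^{-1/8}$, for a dimensional constant $c_0$. Since $\iota_{dy_j}\bar\tau=0$, we have $\dv_Y(h\bar\tau)=0$. The Fourier coefficients of $\dv_z(h\bar\tau)$ are
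\[
q(z,k)=\sum_i\partial_{x_i}\hat h(z,k)\,\iota_{dx_i}\bar\tau\ \in\ \textstyle\bigwedge_{m-1}\tau_z .
\]

By Lemma \ref{l:forms}(e), for $k\neq0$ the contraction $\iota_{k\cdot dy}$ maps $\xi_1(K_z)$ onto $\bigwedge_{m-1}\tau_z$, where $K_z$ is the space $K$ associated with $\tau_z$. Let $\mathsf S(z,k)$ be its right inverse of minimal norm. It is smooth, odd in $k$, and homogeneous of degree $-1$ in $k$. The field
\[
E(z,Y):=\sum_{k\neq0}\frac1{2\pi i}\,\mathsf S(z,k)\,q(z,k)\,e^{2\pi i\,k\cdot Y}
\]
is real, takes values in $\xi_1(K_z)$, and satisfies
\begin{equation}\label{e:divE}
\dv_YE=\dv_z(h\bar\tau).
\end{equation}
Its coefficients are sums of two terms, homogeneous in $k$ of degrees $-1$ and $-9/8$. Recalling that $w=1$ on $\spt f$, we deduce from \eqref{e:per} that
\begin{equation}\label{e:E}
|E|\leq C\,w^{\ell-1}t^{1-n},\qquad|\nabla_zE|\leq C\,w^{\ell-2}t^{1-n}.
\end{equation}

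We now define
\[
W:=h\,\bar\tau-\eps E+\eta\,\chi\,N_z^\per ,
\]
evaluated at $Y=y/\eps-Y_0$. This current is compactly supported in the chart and takes values in $\Lambda$. By \eqref{e:divN} and \eqref{e:divE},
\[
\dv W=-\eps\dv_zE+\eta\dv_z(\chi N_z^\per).
\]
In particular $\partial W$ has no singular part. By \eqref{e:E}, and since $b<n-1$,
\begin{equation}\label{e:dW}
|\partial W|\leq C\,\eta\,w^{\ell-2}\,t^{1-n}.
\end{equation}

\medskip
\emph{Step 2: the correction.} We claim that
\begin{equation}\label{e:GW}
|\bG\partial W|\leq C\eta\,(1+\eps\,w^{\ell-2}t^{2-n})\leq C\eta+C\eta\eps\,\chi t^{-b},
\end{equation}
where the terms containing $w$ or $\chi$ are read as zero outside the chart. The second inequality follows from \eqref{e:young2}. For the first, use \eqref{e:dW} and split the integral which defines $\bG\partial W(z)$ into dyadic shells of radii $r$ around $z$.

The mean of $t^{1-n}$ on the ball $B_r(z)$ is at most $C$ if $r\geq\eps$, and at most $C\max\{t(z),r/\eps\}^{1-n}$ if $r\leq\eps$. On the same ball $w^{\ell-2}\leq C(w(z)^{\ell-2}+r^{\ell-2})$. Thus the shells with $r\geq\eps$ contribute at most $C\eta$, and the others at most
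\[
C\eta\sum_{r\leq\eps}r\,\big(w(z)^{\ell-2}+r^{\ell-2}\big)\max\{t(z),r/\eps\}^{1-n}\leq C\eta\,\big(\eps\,w(z)^{\ell-2}t(z)^{2-n}+1\big).
\]
Here we used $n\geq3$ and $\ell-2\geq n$. This proves \eqref{e:GW}.

Let $y_j$ be the finitely many points with $t=0$ whose leaves $L_j=\{y=y_j\}$ meet $\spt f$, and set
\[
R:=f\,\mathsf D(Y)\,\bar\tau=\sum_j\eps^nf(\cdot,y_j)\cur{L_j}.
\]
This is a Riemann sum for $S$, so
\begin{equation}\label{e:riemann}
|(R-S)(\alpha)|\leq C\eps\|\alpha\|_{C^1}.
\end{equation}
The remaining terms of $W$ have $L^1$ norm at most $C\eta$. Testing with a basis of harmonic forms we conclude that $|\bH W|\leq C\eta$. Define
\[
X:=\eta\chi\,(\rho^\per\,\bar\tau+N_z^\per)-\eps E-\bG\partial W-\bH W .
\]
Then $R+X-S=W-\bG\partial W-\bH W$. By Lemma \ref{l:G}, $X$ takes values in $\Lambda$ and (i) holds. The field $X$ is continuous outside the closed null set $\{t=0\}\cap\spt w$, and $\|X\|_{L^1}\leq C\eta$. Hence $X$ is tame. Together with \eqref{e:riemann}, this also gives (iii) when $\eta$ is small.

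\medskip
\emph{Step 3: positivity.} Since $\vec\phi$ is in the interior of $\cP$, there is $c>0$ such that
\begin{equation}\label{e:margin}
\vec\phi-c\,(\Gamma\tau+N_\tau(e))\in\cP\qquad\text{for all calibrated $\tau$ and all unit }e\in\tau^\perp .
\end{equation}
Since $a>b$, we can also fix $t_0\in(0,\frac14)$ such that $|Y|^{-a}|\bar\tau|\geq\Gamma|A_zY|^{-b}$ whenever $|Y|\leq t_0$.

Outside the chart, and where $t\geq t_0$, we have $|X|\leq C\eta$. So (ii) holds there if $\eta$ is small compared with $\delta$.

Consider now a point with $0<t<t_0$. After an integer translation we can assume $|Y|=t$. Set $e=A_zY/|A_zY|$. By \eqref{e:per} and \eqref{e:GW},
\[
X=\eta\chi\,t^{-a}\,\bar\tau+\eta\chi\,|A_zY|^{-b}N_{\tau_z}(e)-\eps E+X',
\]
where $X'\in\Lambda$ and $|X'|\leq C\eta+C\eta\eps\,\chi t^{-b}$. In view of \eqref{e:margin}, it is enough to show that
\begin{equation}\label{e:goal}
\mu\,\tau_z+\nu\,N_{\tau_z}(e)-\eps E+X'\in\cP,
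\end{equation}
where
\[
\mu:=c\delta\,\Gamma+\eta\chi\,t^{-a}|\bar\tau|,\qquad\nu:=c\delta+\eta\chi\,|A_zY|^{-b}.
\]
By the choice of $t_0$ we have $\mu\geq\Gamma\nu$. If $\eta\leq c\delta$, then \eqref{e:E} and \eqref{e:young1} give
\[
|\eps E|^2\leq C\eps^2(1+\chi t^{-a})(1+\chi t^{-b})\leq C\,\frac{\eps^2}{\eta^2}\,\mu\nu .
\]
Moreover $|X'|\leq C(\eta/\delta+\eps)\,\nu$. We choose first $\eta$ small compared with $\delta$, and then $\eps$ small compared with $\eta$. Proposition \ref{p:field}(ii) then applies and yields \eqref{e:goal}.\qed

\part{Proof of Theorem \ref{t:main}: the iteration}

\section{The approximating sequence}

\subsection{Splitting into elementary currents}

\begin{lemma}\label{l:split}
Let $D$ be tame and uniformly positive, and let $\sigma>0$. Then there are elementary currents $S_1,\dots,S_I$, in charts of diameter less than $\sigma$, such that $D'=D-\sum_iS_i$ is tame and uniformly positive, and $\|D'\|_{L^1}\leq\sigma$.
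\end{lemma}

\begin{proof}
Let $O$ be an open set of full measure on which $D$ is continuous, and let $\sigma'=\sigma/(1+{\rm Vol}(M))$. Fix $z\in O$ and $s\in(0,1)$ with $s|D(z)|<\sigma'$. The vector $(1-s)D(z)$ is a finite positive combination of calibrated planes. We approximate each of them with Lemma \ref{l:charts}. This gives a field $F_z$ near $z$, which is a positive combination of the fields $\bar\tau$ of finitely many small calibrated charts, such that $D(z)-F_z(z)$ is as close as we wish to $sD(z)$.

The vector $sD(z)$ is in the interior of $\cP$. So, by continuity, there are $\delta_z>0$ and a neighbourhood $V_z\subset O$ of $z$, contained in all these charts, on which
\[
D-F_z-\delta_z\vec\phi\in\cP\qquad\text{and}\qquad|D-F_z|<\sigma'.
\]
Choose a compact set $O'\subset O$ with $\int_{M\setminus O'}|D|<\sigma'$. Choose finitely many nonnegative $\vartheta_j\in C_c^\infty(V_{z_j})$ whose sum is at most $1$ everywhere and equals $1$ on $O'$. Each $\vartheta_jF_{z_j}$ is a finite sum of elementary currents, and
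\[
D'=\Big(1-\sum_j\vartheta_j\Big)D+\sum_j\vartheta_j\,(D-F_{z_j})
\]
has the required properties.
\end{proof}

\subsection{The iteration}
Fix a sequence of balls $B_k$, $k\geq0$, in which every member of a countable base for the topology of $M$ occurs infinitely often. Fix also nonzero nonnegative functions $\zeta_k\in C^\infty_c(B_k)$.

We construct finite sums $R_k$ of calibrated discs with smooth compactly supported multiplicities, and tame uniformly positive fields $D_k$. We start from $R_0=0$ and $D_0=T_0$, which is uniformly positive because $M$ is compact.

Given $R_k$ and $D_k$, note that $D_k(\zeta_k\phi)>0$. Choose $0<\sigma_k\leq2^{-k-3}\sigma$ so small that
\begin{equation}\label{e:dense}
2\sigma_k\|\zeta_k\phi\|_{C^1}<D_k(\zeta_k\phi).
\end{equation}
Lemma \ref{l:split}, applied with $\sigma_k$, gives $D_k=D'+\sum_{i=1}^IS_i$, where $D'-2\delta'\vec\phi\in\cP$ for some $0<\delta'\leq\sigma_k$. We apply Proposition \ref{p:conc} to $S_1,\dots,S_I$ in turn, with $\delta=\delta'/I$, and each time with $Z$ equal to the union of all the discs produced so far. Call $R^i$ and $X^i$ the resulting currents, and set
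\[
R_{k+1}=R_k+\sum_iR^i,\qquad D_{k+1}=D'+\sum_iX^i .
\]
Then $D_{k+1}$ is tame and $D_{k+1}-\delta'\vec\phi\in\cP$, so the construction can continue. Moreover $(R_{k+1}+D_{k+1})-(R_k+D_k)$ is a boundary, and
\begin{equation}\label{e:step}
\|D_{k+1}\|_{L^1}\leq2\sigma_k,\qquad|(R_{k+1}-R_k-D_k)(\alpha)|\leq2\sigma_k\|\alpha\|_{C^1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
The form $\phi$ is closed and $R_k+D_k-T_0$ is a boundary. Therefore
\[
\mass(R_k)=R_k(\phi)\leq(R_k+D_k)(\phi)=T_0(\phi).
\]
Since each $R_{k+1}-R_k$ is positive, the sequence $R_k$ converges in mass to a calibrated rectifiable current $T=\sum_j\psi_j\cur{L_j}$. By construction $\cH^m(L_i\cap L_j)=0$ for $i\neq j$.

By \eqref{e:step} the fields $D_k$ tend to zero in $L^1$. Thus $T-T_0$ is the limit of the boundaries $R_k+D_k-T_0$, and so it vanishes on closed forms. Finally \eqref{e:step} gives
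\[
|(T-T_0)(\alpha)|\leq\sum_k4\sigma_k\|\alpha\|_{C^1}\leq\sigma\|\alpha\|_{C^1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hodge}]
The harmonic representative $W$ of a class in $H_\phi$ takes values in $\Lambda$. The classes for which $W$ is strictly positive form an open cone of $H_\phi$, which contains the class of $\vec\phi$. By Theorem \ref{t:main}(i), each of them contains a calibrated rectifiable cycle. For a general class we write $W=(W+s\vec\phi)-s\vec\phi$ with $s$ large.
\end{proof}

\section{The limit is not a superposition of integral cycles}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
By \eqref{e:dense} and \eqref{e:step} we have $(R_{k+1}-R_k)(\zeta_k\phi)>0$. So one of the discs added at step $k$ meets $B_k$, has diameter less than $\sigma_k$, and has nonzero multiplicity. It follows that every nonempty open set $U$ contains the closure of a disc $L_j$ with $\psi_j\not\equiv0$.

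Fix such $U$ and $j$, and let $O=L_j\setminus\spt\psi_j$, a nonempty open subset of $L_j$. The other discs meet $L_j$ in null sets, and hence
\[
\|T\|(L_j)>0,\qquad\|T\|(O)=0 .
\]
Assume that $T=\int A_s\,d\lambda(s)$ in $U$, as in the statement. All these currents are calibrated by $\phi$, so $\|T\|=\int\|A_s\|\,d\lambda(s)$ in $U$. We can therefore find $A=A_s$ with
\begin{equation}\label{e:contra}
\|A\|(L_j)>0,\qquad\|A\|(O)=0 .
\end{equation}

The metric $g$ is Ricci-flat, hence real analytic \cite{DK}. The minimal submanifolds $L_j$ and $\reg(A)$ are then real analytic as well \cite{Mo}. By Theorem \ref{t:almgren} the set $L'=L_j\setminus\sing(A)$ is connected and has full measure in $L_j$.

Consider the set of points of $L'$ which have a neighbourhood in $L'$ contained in $\reg(A)$. It is open. It is nonempty, because by \eqref{e:contra} the two analytic submanifolds meet in a set of positive measure. It is closed in $L'$ by analytic continuation, since each of its limit points in $L'$ belongs to $\spt A\setminus\sing(A)$. Thus $L'\subset\reg(A)$. This gives $\|A\|(O)\geq\cH^m(O)>0$, in contradiction with \eqref{e:contra}.
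\end{proof}

\end{document}
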